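# Percolation at one half on planar graphs: resistance, type and isoperimetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** For site percolation with parameter 1/2 on an arbitrary planar graph, we show that connection probabilities decay exponentially in the effective resistance, with universal constants. Hence no recurrent planar graph percolates at 1/2, and a bounded degree triangulation of the plane percolates at 1/2 if and only if it is transient. This proves a conjecture of Benjamini and its converse. We also settle the isoperimetric conjecture of Benjamini and Schramm for bounded degree triangulations: isoperimetric dimension 2 forces $p_c\le 1/2$, and no smaller dimension does. Finally, nonamenability forces $p_c<1/2$. No symmetry is assumed.

## 1. Introduction

Under $\mathbb P_p$, each vertex of a locally finite graph is independently black with probability $p$ and white otherwise. The threshold for an infinite black cluster is $p_c$. A *disc triangulation* is the graph of a locally finite simplicial triangulation of the plane. We write $\partial S$ for the outer vertex boundary of a vertex set $S$.

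Triangulations are self-matching, so $1/2$ is their self-dual point. Building on work with Li, Grimmett [G] showed that a 2-connected, one-ended, quasi-transitive plane graph satisfies $p_c+p_u\ge1$, where $p_u$ is the uniqueness threshold. Equality holds exactly when emptying the separating triangles leaves a triangulation. Without symmetry, the role of $1/2$ is the subject of three problems about a bounded degree disc triangulation $G$.

1. Benjamini [B, Conjecture 2.1] conjectured that $G$ percolates at $1/2$ if it is transient, and asked whether the converse holds.
2. Benjamini and Schramm [BS1, Conjecture 3] conjectured that an isoperimetric inequality forces $p_c\le1/2$. Their strongest form assumes only $|\partial S|/\log|S|\to\infty$. The version in [B, §2.1] assumes $|\partial S|\ge c|S|^\alpha$ for some $\alpha>0$.
3. Is $p_c<1/2$ whenever $G$ is nonamenable [B, §2.1]? The transitive case is in [BS2].

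### Previous results

Peled [P] solved Problem 1 with $1/2$ replaced by a small universal constant $p_0$ in the recurrent case, and by $1-p_0$ in the transient case. Georgakopoulos and Panagiotis [GP] proved $p_c\le1/2$ for *bond* percolation under the hypotheses of Problems 1 and 2. Haslegrave and Panagiotis [HP] proved $p_c\le2/3$ when the minimum degree is at least 6, and $p_c<1/2$ when it is at least 7.

Glazman, Harel and Zelesko [GHZ] proved that every planar graph has zero or infinitely many infinite clusters when $p\le1/2$. They deduced that invariantly amenable unimodular planar graphs do not percolate at $1/2$. The general Russo–Seymour–Welsh (RSW) theorems [K, KT] require symmetries.

### New results

For a function $g$ on the vertices, let $\mathcal E(g)=\sum_e|\nabla g(e)|^2$. Let $\mathcal E_U(g)$ be the same sum over edges with both ends in $U$. The effective resistance between a vertex $a$ and a set $B\not\ni a$ is given by
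$$R(a,B)^{-1}=\min\{\mathcal E(g): g(a)=0,\ g|_B=1\}.$$
Write $a\leftrightarrow B$ if some path from $a$ to $B$ has all its interior vertices black.

**Theorem A.** *Let $G$ be a finite plane graph.*

*(a) If $a,b$ are nonadjacent vertices on a common face, then $\mathbb P_{1/2}(a\not\leftrightarrow b)\ge e^{-25/R(a,b)}$.*

*(b) There are universal constants $c,C>0$ such that $\mathbb P_{1/2}(a\leftrightarrow B)\le Ce^{-cR(a,B)}$ for all $a$ and $B$.*

**Theorem B.** *A recurrent planar graph almost surely has no infinite cluster at $p=1/2$. A transient bounded degree disc triangulation almost surely has one.*

In the second case there are infinitely many infinite clusters, by [GHZ].

**Theorem C.** *(a) Let $G$ be a bounded degree disc triangulation of isoperimetric dimension at least 2, meaning that $\inf_S|\partial S|/|S|^\alpha>0$ for every $\alpha<1/2$, the infimum being over finite nonempty sets. Then $p_c(G)\le1/2$.*

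*(b) For every $\alpha<1/2$ there is a bounded degree disc triangulation with $\inf_S|\partial S|/|S|^\alpha>0$ and $p_c>1/2$.*

**Theorem D.** *Every nonamenable bounded degree disc triangulation has $p_c<1/2$.*

Here are three consequences.

* **A Harris–Kesten theorem without symmetry.** A bounded degree disc triangulation quasi-isometric to $\mathbb Z^2$ has $p_c=1/2$ and no infinite cluster at $1/2$. Indeed, recurrence and isoperimetric dimension are quasi-isometry invariants.
* **Minimum degree six.** Angel, Benjamini and Horesh [ABH] proved that disc triangulations of minimum degree at least 6 have isoperimetric dimension at least 2, and conjectured that $p_c\le1/2$. Theorem C proves this for bounded degree.
* **RSW without symmetry.** Tile the unit square by finitely many squares, with at most three meeting at a point and each touching at most $\Delta$ others. Add vertices $a,b$ for the top and bottom sides. Using the heights of the centres as a test function gives $1/R(a,b)\le(\Delta+1)/2$. By Theorem A(a) and duality, a black left–right crossing has probability at least $e^{-13(\Delta+1)}$.

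Benjamini [B, Conjecture 2.2] predicts a bound independent of $\Delta$ in the last statement. We do not prove that.

### Method

Our starting point is an orthogonality identity from OpenAI's work on Voronoi percolation [O, §2]. There it is combined with known crossing estimates to obtain Cardy's formula. We reprove the identity and use it to *produce* crossing estimates on every planar graph.

Theorem C(a) needs a second idea. A small increase of $p$ pays for randomly deleting regions at every scale of a circle packing. This lets us replace the exponent 2 in $\mathcal E$ by a larger one when $p<1/2$.

We use the Harris inequality, Russo's formula and standard facts about electrical networks [LP]. Deleting loops and repeated edges does not change connectivity and can only increase resistance. So it suffices to prove Theorem A for simple connected graphs, and we may apply it after contractions.

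## 2. Separating cycles and flows

An *even subgraph* is an edge set in which every vertex has even degree. If the maximum degree is 3, it is a disjoint union of cycles.

**Lemma 1.** *Let $\Gamma$ be a finite connected loopless plane graph in which two nonadjacent vertices $x,y$ have degree 1 and all others have degree 3. Let $\eta$ be a uniformly random even subgraph. Let $S$ be the number of cycles of $\eta$ that meet every path from $x$ to $y$. Then every unit flow $\theta$ from $x$ to $y$ satisfies*
$$\mathbb E S\le\sum_e\theta(e)^2.$$

*Proof.* Consider pairs $(L,K)$, where $L$ is a cycle and $K$ is a component of the topological space $\Gamma\setminus L$. The vertices of $L$ are removed along with its edges. Give $(L,K)$ the weight $\mathbb P(L\subset\eta)$, and work in the resulting complex $\ell^2$ space.

For an edge $e$, let $H_e(L,K)$ be the indicator that the interior of $e$ lies in $K$. For a vertex $t$ with edges $e_0,e_1,e_2$ in anticlockwise order, put
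$$Z_t=H_{e_0}+\omega H_{e_1}+\omega^2H_{e_2},\qquad \omega=e^{2\pi i/3}.$$
If $t\notin L$, then $Z_t(L,\cdot)=0$. If $t\in L$, let $e_j$ be the edge at $t$ not used by $L$, and write $j=j_t(L)$. Then $Z_t(L,K)=\omega^{j}$ for the component $K$ containing the interior of $e_j$, and $Z_t(L,K)=0$ for the others. At most one cycle of $\eta$ passes through $t$, so $\|Z_t\|\le1$.

The identity from [O] is
$$\langle Z_t,Z_u\rangle=0\qquad(t\ne u).\tag{1}$$
To prove it, note that the left side equals
$$\sum_L\mathbb P(L\subset\eta)\,\omega^{j_t(L)-j_u(L)},$$
summed over cycles $L$ through $t$ and $u$ for which some path from $t$ to $u$ uses no edge of $L$.

Let $\mathcal O$ be the family of edge sets whose odd vertices are exactly $t$ and $u$. If such a path exists, symmetric difference with it is a bijection between even subgraphs containing $L$ and members of $\mathcal O$ containing $L$. If no such path exists, no member of $\mathcal O$ contains $L$. Hence $\langle Z_t,Z_u\rangle$ is a multiple of
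$$\sum_{\zeta\in\mathcal O}\ \sum_{L\subset\zeta:\ t,u\in L}\omega^{j_t(L)-j_u(L)}.$$

If the inner sum is nonempty, the component of $t$ in $\zeta$ consists of three internally disjoint paths from $t$ to $u$. The three possible cycles $L$ each omit one path. By planarity the paths leave $t$ and $u$ in opposite cyclic orders, so $j_u(L)\equiv l-j_t(L)\pmod 3$ for a fixed $l$. The inner sum is therefore $\sum_{j=0}^2\omega^{2j-l}=0$. This proves (1).

Let $\theta_{t,j}$ be the flow into $t$ along $e_j$. These three numbers sum to zero, so $\theta_{t,j}=\operatorname{Re}(\alpha_t\omega^j)$ for some $\alpha_t$ with $|\alpha_t|^2=\frac23\sum_j\theta_{t,j}^2$. Contributions from the two ends of an internal edge cancel, giving
$$\operatorname{Re}\sum_t\alpha_tZ_t=H_{e_x}-H_{e_y},$$
where $e_x,e_y$ are the edges at $x,y$. By (1),
$$2\,\mathbb ES=\|H_{e_x}-H_{e_y}\|^2\le\sum_t|\alpha_t|^2\le\tfrac43\sum_e\theta(e)^2.\qquad\square$$

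## 3. Proof of Theorem A

In this section $p=1/2$. For nonadjacent $a,b$, a *crossing cluster* is a monochromatic cluster of $G-\{a,b\}$ adjacent to both $a$ and $b$. Let $N$ be the number of black crossing clusters. The next lemma uses the arc-splitting argument of [GHZ].

**Lemma 2.** *In every finite plane graph, $\mathbb P(a\not\leftrightarrow b)\ge8^{-4\mathbb EN-2}$.*

*Proof.* For a set $I$ of neighbours of $a$, let $\phi(I)$ be the probability that $I$ meets no black crossing cluster. Then $\phi(\{v\})\ge1/2$, and $\phi(I\cup J)\ge\phi(I)\phi(J)$ by Harris.

Divide the neighbours of $a$, in cyclic order, into arcs, closing each arc as soon as $\phi\le1/4$. This gives arcs $I_1,\dots,I_n$ and a possibly empty remainder, all with $\phi\ge1/8$. Hence $\mathbb P(a\not\leftrightarrow b)\ge8^{-n-1}$.

Call $j\le n/2$ successful if $I_{2j-1}$ meets a black crossing cluster and $I_{2j}$ meets a white one. This has probability at least $1/2$. Different successful indices give different black clusters. Otherwise a cycle through $a$, avoiding $b$ and black apart from $a$, would separate two white crossing clusters, although both are adjacent to $b$. So $\mathbb EN\ge\lfloor n/2\rfloor/2$, which gives $n\le4\mathbb EN+1$. $\square$

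### Proof of Theorem A(a)

Let $R=R(a,b)$, and choose $g$ with $g(a)=0$, $g(b)=1$ and $\mathcal E(g)=1/R$. Add two edges from $a$ to $b$ inside their common face. Make the digon between these edges the outer face.

*Step 1: triangulating at bounded cost.* In each inner face, attach a triangle to every side, giving its new vertex the mean of the values of $g$ at the other two. Repeat this in the remaining polygon, for $k$ rounds in total. A side with increment $d$ creates additional energy at most $\sum_{i\ge1}2^i4^{-i}d^2=d^2$.

The remaining polygon $v_1,\dots,v_n$ has $n=O(2^k)$ sides, each with increment at most $\delta=O(2^{-k})$. Inside it, place a cycle of new vertices $v_i'$ with $g(v_i')=g(v_i)$, and join $v_i'$ to $v_i$ and $v_{i+1}$. Triangulate this new cycle by repeatedly cutting off a vertex where $g$ is largest. Every edge added in this way has increment at most $\delta$, so their total energy is $O(2^{-k})$.

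For large $k$ we obtain a triangulated digon $T\supset G$, simple apart from its two boundary edges, in which
$$\mathcal E(g)\le3/R+5.$$

*Step 2: counting clusters.* Let $\Gamma$ be the dual of $T$, with a vertex in each triangle and leaves $x,y$ on the two boundary edges. Rotating $\nabla g$ gives a unit flow from $x$ to $y$ with the same energy. Colour $a$ and $b$ black. Taking the duals of the bichromatic edges is then a bijection from colourings of the other vertices to even subgraphs $\eta$ of $\Gamma$.

Let $W$ be a white crossing cluster, and let $\pi$ be a path from $a$ to $b$ through $W$. Let $L$ be the cycle of $\eta$ crossing the first edge of $\pi$. Then $a,b,x,y$ are outside $L$ and $W$ is inside, so $L$ also crosses the last edge of $\pi$.

Every path from $x$ to $y$ in $\Gamma$ crosses $\pi$, either along $L$ or inside $L$. It therefore meets $L$. The white vertices alongside $L$ form a connected set, so $L$ determines $W$.

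By Lemma 1 and colour symmetry, $\mathbb EN\le3/R+5$ in $T$ with its boundary edges removed. That graph contains $G$, so Lemma 2 gives
$$\mathbb P(a\not\leftrightarrow b\text{ in }G)\ge8^{-12/R-22}.$$

*Step 3: removing the additive constant.* Apply this inequality to $n$ copies of $G$ glued in parallel at $a$ and $b$. The resulting graph is plane, has $a,b$ on a common face, and has resistance $R/n$. Taking $n$th roots and letting $n\to\infty$ gives $\mathbb P(a\not\leftrightarrow b)\ge8^{-12/R}\ge e^{-25/R}$. $\square$

### Proof of Theorem A(b)

*Step 1: if $R(a,b)\ge50$, then $\mathbb P(a\not\leftrightarrow b)\ge8^{-10}$.* Explore the black clusters of the neighbours of $a$ in $G-\{a,b\}$, one at a time. Once a crossing cluster has been found, deleting all revealed vertices puts $a$ and $b$ on a common face. It does not decrease their resistance.

By part (a), the conditional probability of finding another crossing cluster is at most $1-e^{-1/2}<1/2$. Thus $\mathbb EN\le2$, and Lemma 2 applies.

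*Step 2: level sets.* Let $B$ be arbitrary and $R=R(a,B)$. Let $\psi$ be harmonic off $\{a\}\cup B$, with $\psi(a)=0$ and $\psi|_B=R$. Then $\mu(y)=\sum_{u\sim y}(\psi(y)-\psi(u))$ defines a probability measure on $B$.

For $0\le t<R$, the set $\{\psi\le t\}$ is connected by the minimum principle. So every component $K$ of $\{\psi>t\}$ has connected complement. Also $\mu(K)>0$, since $\mu(K)$ is the current entering $K$.

Let $t<t'<R$, and let $K'\subset K$ be a component of $\{\psi>t'\}$. Put $\chi=(\min(\psi,t')-t)\mathbf 1_K$. On edges oriented towards increasing $\psi$, we have $0\le\nabla\chi\le\nabla\psi$. Hence
$$\mathcal E(\chi)\le\langle\nabla\chi,\nabla\psi\rangle=(t'-t)\mu(K).$$
Contracting $K^c$ and $K'$ therefore gives a planar graph in which
$$R(K^c,K')\ge(t'-t)/\mu(K).\tag{2}$$

*Step 3: one target.* If $B=\{b\}$, each set $\{\psi>t\}$ is connected and has mass 1. Apply (2) and Step 1 with $t=0,50,100,\dots$ and $t'=t+50<R$. The corresponding crossing events depend on the disjoint sets $\{t<\psi\le t'\}$. Thus $\mathbb P(a\leftrightarrow b)\le Ce^{-cR}$.

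*Step 4: arbitrary targets.* We may assume $R\ge1$. For $y\in B$, let $K_t(y)$ be its component in $\{\psi>t\}$. The sets
$$I_j(y)=\{t\in[0,R):2^{-j-1}<\mu(K_t(y))\le2^{-j}\},\qquad j\ge0,$$
are intervals partitioning $[0,R)$. Put $\ell_j=R2^{-j/2}/8$. Since $\sum_j2\ell_j<R$, some $I_j(y)$ contains two consecutive multiples $t<t'$ of $\ell_j$. A path from $a$ to $y$ crosses from $K_t(y)^c$ to $K_{t'}(y)$.

For a given $j$, there are at most $8\cdot2^{j/2}$ choices of $t'$. For each, there are at most $2^{j+1}$ choices of $K_{t'}(y)$. By (2) and Step 3,
$$\mathbb P(a\leftrightarrow B)\le C\sum_{j\ge0}2^{3j/2}e^{-cR2^{j/2}/8}\le C'e^{-c'R}.\qquad\square$$

We will use the theorem in the following form.

**Corollary 3.** *Let $G$ be planar, let $A$ be a connected vertex set, and let $g$ vanish on $A$. For every vertex set $U$,*
$$\mathbb P_{1/2}(\text{a black path in }U\text{ joins }A\text{ to }\{g\ge1\})\le Ce^{-c/\mathcal E_U(g)}.$$

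*Proof.* By exhaustion, assume $U$ is finite. Identifying $A\cap U$ to one vertex in $G[U]$ gives a minor of $G$, which is planar. Apply Theorem A(b), using $\min(g,1)$ as a test function. $\square$

## 4. Proof of Theorem B

In a recurrent graph, the resistance from a vertex to the sphere of radius $n$ around it tends to infinity. The first assertion therefore follows from Theorem A(b).

From now on $G$ is a disc triangulation with degrees at most $\Delta$, and constants may depend on $\Delta$. We use the standard fact that, for finite connected $K$, the set $\partial K$ contains a cycle surrounding $K$. It implies the following.

**(Duality)** *Let $F$ be finite and connected. If no infinite component of $G[W]$ meets $F\cup\partial F$, then some cycle disjoint from $F\cup W$ surrounds $F$.*

Indeed, take $K$ to be the union of $F$ and the components of $G[W]$ meeting $F\cup\partial F$.

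A unit flow on $G$ from a vertex to infinity can be transferred to the dual graph. Assign an incident triangle to each vertex, and replace each edge by a dual path of length at most $2\Delta$ between the triangles assigned to its ends. This operation is local and bounded on every $\ell^s$. It gives a dual unit flow $\xi$ from a triangle $t_0$.

We regard $\xi$ as a function on oriented edges of $G$. Its sum around a cycle is $\pm1$ if the cycle surrounds $t_0$, and zero otherwise.

**Lemma 4.** *Let $F$ be a finite connected set containing the vertices of $t_0$, and suppose $|\xi|\le1/10$ on $G-F$. There are a connected set $A$ and a function $g$ vanishing on $A$, with $|\nabla g|\le4|\xi|$, such that every cycle in $G-F$ surrounding $F$ meets both $A$ and $\{g=1\}$.*

*Proof.* Integrate $\xi$ to a function $\psi$ from the vertices to $\mathbb R/\mathbb Z$, and let $\|\psi\|$ be its distance from 0. Set $g=0$ where $\|\psi\|\le1/10$ and $g=1$ where $\|\psi\|\ge4/10$, interpolating linearly in between.

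Along a surrounding cycle, $\psi$ winds once in steps of size at most $1/10$. So the cycle meets both $\{g=0\}$ and $\{g=1\}$. By duality, $\{g=0\}$ has an infinite component $A$ meeting $F\cup\partial F$. Every surrounding cycle meets $A$. $\square$

Corollary 3, applied to the white vertices, now gives
$$\mathbb P_{1/2}(\text{a white cycle in }G-F\text{ surrounds }F)\le C\exp\Big(-c\Big/\sum_{e\subset G-F}\xi(e)^2\Big).\tag{3}$$

If $G$ is transient, we can take $\xi\in\ell^2$. The right side then tends to zero as $F$ exhausts $G$. By duality, an infinite black cluster exists almost surely. $\square$

## 5. An arm estimate in circle packings

By He and Schramm [HS], $G$ is the tangency graph of a packing of closed discs $D_v$, of radii $r_v$. Identify each vertex with the centre of its disc. The straight-line drawing is a locally finite triangulation of $\mathbb C$ if $G$ is recurrent, and of the open unit disc if $G$ is transient.

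By the ring lemma [RS], $r_u\le\Lambda r_v$ for neighbours $u,v$, where $\Lambda=\Lambda(\Delta)\ge2$. For any $u\ne v$,
$$r_v\le|u-v|\qquad\text{and}\qquad r_v\le C\operatorname{dist}(u,D_v).\tag{4}$$

For the second inequality, note that in each triangle at $v$ the opposite side is disjoint from $D_v$. The ratios of radii range over a compact set, so these triangles cover the $cr_v$-neighbourhood of $D_v$. The interior of their union contains no other vertex.

**Lemma 5.** *There is $\gamma\in(0,1/2]$ such that the following holds for $p\le1/2$ and $r_x\le h\le h'$. The probability that a black path joins $\{v:|v-x|\le h\}$ to $\{v:|v-x|\ge h'\}$ is at most $C(h/h')^\gamma$.*

*Proof.* Let $A$ be the set of vertices whose discs meet the closed ball of radius $h$ about $x$. It is connected, as one sees by following line segments from $x$ in the convex triangulated region. By (4), its vertices are within distance $C_0h$ of $x$.

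We may assume $L=\log(h'/(C_0h))\ge1$. Put $\rho_v=\max(|v-x|,h)$, and let $g(v)$ be $L^{-1}\log(\rho_v/(C_0h))$ truncated to $[0,1]$.

Since $r_v\le\rho_v$, comparing areas gives $\sum_{\rho_v\le t}r_v^2\le4t^2$. The ring lemma and a dyadic decomposition yield
$$\mathcal E(g)\le\frac C{L^2}\sum_{\rho_v\le h'}\frac{r_v^2}{\rho_v^2}\le\frac CL.$$
Apply Corollary 3. $\square$

## 6. Proof of Theorem C(a)

### Improving the exponent below one half

**Proposition 6.** *For each $q\in(0,1/2)$ there are $s\in(2,3)$ and $C$, depending only on $q$ and $\Delta$, with the following property.*

*Let $U$ be a finite set of vertices whose discs lie in a ball of radius $4\ell$. Let $g$ vanish on a connected set $A$. Let $E$ be the event that $U$ contains a black connected set of Euclidean diameter at least $\ell$ that meets both $A$ and $\{g\ge1\}$. Then*
$$\mathbb P_q(E)\le C\Big(\sum_{e\subset U}|\nabla g(e)|^s\Big)^2.$$

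The proof compares two derivatives, in the manner of Aizenman and Grimmett [AG]. In place of their local surgery we use the two-function inequality of [OSSS]. Let $f,f'$ be $\{0,1\}$-valued functions of finitely many independent bits. If a randomized algorithm determining $f'$ reveals bit $v$ with probability $\delta_v$, then
$$|\operatorname{Cov}(f,f')|\le\sum_v\delta_v\,\mathbb P(v\text{ is pivotal for }f).\tag{5}$$

*Proof of Proposition 6.* Rescale so that $\ell=1$. All paths are taken in $U$, and $p\in[q,1/2]$.

*Step 1: blocks.* Choose $\lambda\ge2$ so that the bound in Lemma 5 is at most $1/2$ when $h'=\lambda h$.

For each dyadic $h<1/(2\lambda)$, choose a maximal $h$-separated subset of $\{v\in U:r_v\le h\}$. For each chosen $x$, define the *block*
$$Q=Q(x,h)=\{v\in U:|v-x|\le h\}.$$
Blocks are indexed by the pairs $(x,h)$, and there are finitely many. A vertex $v$ lies in a block at every allowed scale $h\ge r_v$.

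Let $J_Q$ be the event that no black path joins $Q$ to a vertex at distance at least $\lambda h$ from $x$. It is decreasing, and $\mathbb P_p(J_Q)\ge1/2$.

*Step 2: revealments are summable over scales.* We determine $J_Q$ by exploring from a random circle, as in [DRT]. Let $W_Q$ consist of the vertices of $U$ within distance $\lambda h$ of $x$, together with their neighbours in $U$. By (4) and the ring lemma, $|v-x|\le Ch$ and $r_v\le Ch$ on $W_Q$.

Choose $t$ uniformly in $[h,2h]$. Call $v\in W_Q$ a *seed* if $D_v$ meets the circle of radius $t$ about $x$. Reveal the seeds and explore their black clusters in $W_Q$. This determines $J_Q$, because a path violating $J_Q$ contains a seed by the time it first reaches distance $\lambda h$.

Put $d=\big||v-x|-t\big|$. If $v$ is a seed, then $d\le r_v$. Otherwise $v$ is revealed only if a black path joins one of its neighbours to a seed $y$. In that case $d\le|v-y|+r_y\le2|v-y|$.

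By Lemma 5, given $t$, the vertex $v$ is thus revealed with probability at most $C(r_v/d)^\gamma$. Averaging over $t$, its revealment satisfies
$$\delta_v(Q)\le C(r_v/h)^\gamma\,\mathbf 1_{\{v\in W_Q\}}.$$
At each scale, $v$ belongs to boundedly many sets $W_Q$, and it belongs to none unless $h\ge r_v/C$. Therefore
$$\sum_Q\delta_v(Q)\le C_1\qquad\text{for every }v,\tag{6}$$
where we take $C_1\ge1$.

*Step 3: deleting blocks.* Delete each block independently with probability $\kappa\le1/2$. Let $U'$ be the set of vertices in no deleted block. Let $f$ be the indicator that $E$ occurs within $U'$, and put $\pi(p,\kappa)=\mathbb Ef$. Let $f^Q\le f$ be the same indicator with $Q$ forcibly deleted. Russo's formula gives
$$\partial_p\pi=\sum_v\mathbb P(v\text{ is pivotal for }f),\qquad-\partial_\kappa\pi=\frac1{1-\kappa}\sum_Q\mathbb E[f-f^Q].$$

On $J_Q$, no black connected set of diameter at least 1 meets $Q$, so $f=f^Q$. Condition on the deletions. Harris gives
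$$\mathbb E[f\mathbf 1_{J_Q}]=\mathbb E[f^Q\mathbf 1_{J_Q}]\le\mathbb P(J_Q)\,\mathbb Ef^Q.$$
Combining this with (5),
$$\tfrac12\mathbb E[f-f^Q]\le-\operatorname{Cov}(f,\mathbf 1_{J_Q})\le\sum_v\delta_v(Q)\,\mathbb P(v\text{ is pivotal for }f).$$

Average over the deletions, sum over $Q$, and use (6). We obtain $-\partial_\kappa\pi\le4C_1\partial_p\pi$. Integrating along a line gives
$$\mathbb P_q(E)=\pi(q,0)\le\pi(1/2,\kappa_0),\qquad\kappa_0=\frac{1/2-q}{4C_1}.\tag{7}$$

*Step 4: the surviving energy.* Write $1-\kappa_0=2^{-\varepsilon}$, so that $0<\varepsilon<1$. Define $s\in(2,3)$ by $1-2/s=\varepsilon/6$, and put $m=\sum_{e\subset U}|\nabla g(e)|^s$.

By Step 1, $\mathbb P(v\in U')\le Cr_v^\varepsilon$. Choose an endpoint $v(e)$ of each edge. The inequalities of Minkowski and Hölder give
$$\|\mathcal E_{U'}(g)\|_{L^3}\le C\sum_{e\subset U}|\nabla g(e)|^2r_{v(e)}^{\varepsilon/3}\le Cm^{2/s}\Big(\sum_{v\in U}r_v^2\Big)^{\varepsilon/6}\le Cm^{2/s}.$$

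Apply Corollary 3 conditionally on $U'$, and use $e^{-c/z}\le Cz^3$. Together with (7), this gives $\mathbb P_q(E)\le Cm^{6/s}$. Since $6/s\ge2$, the claim follows when $m\le1$. It is trivial when $m>1$. $\square$

### From isoperimetry to percolation

Fix $p\in(1/2,1)$, and take $s$ from Proposition 6 with $q=1-p$. By Theorem B we may assume that $G$ is recurrent, so its packing is locally finite in $\mathbb C$.

Put $r=s/(s-1)$ and choose $d$ with $r<d<2$. The isoperimetric hypothesis and the coarea formula give $\|f\|_{d/(d-1)}\le C\|\nabla f\|_1$ for finitely supported $f$. Applying this to $|f|^{r(d-1)/(d-r)}$ and using Hölder gives the Sobolev inequality
$$\|f\|_{rd/(d-r)}\le C\|\nabla f\|_r.$$

In particular, for a fixed vertex $o$, the functional $\nabla f\mapsto f(o)$ is bounded in the $\ell^r$ norm. By Hahn–Banach it is represented by an element of $\ell^s$, which up to sign is a unit flow from $o$ to infinity. Transfer it to a dual flow $\xi\in\ell^s$.

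Choose $F\ni o$, $A$ and $g$ as in Lemma 4. Then $\sum_e|\nabla g(e)|^s<\infty$. Normalize the packing so that $o=0$ and $r_o=1$. For $i\ge0$, let $V_i=\{v:2^i\le|v|<2^{i+1}\}$, and let $m_i$ be the sum of $|\nabla g|^s$ over edges meeting $V_i$. Then $\sum_i m_i<\infty$.

Let $E_{i,k}$ be the event that some white cycle in $G-F$ surrounds $F$, has its nearest vertex to 0 in $V_i$, and has its farthest in $V_k$. Such a cycle has diameter at least $2^k$, and it meets both $A$ and $\{g=1\}$. Proposition 6 and Lemma 5, applied to the white vertices, give
$$\mathbb P_p(E_{i,k})\le C\min\big\{(m_i+\dots+m_k)^2,\ 2^{-\gamma(k-i)}\big\}\le C2^{-\gamma(k-i)/2}(m_i+\dots+m_k).$$

This is summable over $i\le k$. By Borel–Cantelli and local finiteness, almost surely only finitely many white cycles in $G-F$ surround $F$. Duality, applied to a finite connected set containing $F$ and all these cycles, gives an infinite black cluster. $\square$

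## 7. Proof of Theorem D

Let $G$ be nonamenable. Constants in this section may depend on $G$, but not on the vertex $x$.

*Step 1: uniform percolation at $1/2$.* The transition operator $P$ of simple random walk has norm less than 1. The unit current from $x$ is, up to sign, the gradient of $\sum_kP^k(\cdot,x)/\deg x$. Terms with $k\le n$ vanish outside the graph ball of radius $n$ about $x$. So the energy of the current outside that ball tends to zero as $n\to\infty$, uniformly in $x$.

By (3) and duality, a graph ball of fixed radius about $x$ meets an infinite black cluster with probability at least $1/2$. By Harris, $x$ itself lies in one with probability bounded below.

Since $G$ is transient, it is packed in the unit disc. Put
$$B_x=\{v:|v-x|\le\lambda r_x\},\qquad B_x^+=\{v:|v-x|\le2\lambda r_x\}.$$
By Lemma 5, we can fix $\lambda$ so that, with $\mathbb P_{1/2}$-probability at least some $c_1>0$, the black cluster of $x$ within $B_x$ is infinite.

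*Step 2: a finite-size criterion.* For $n\ge1$ let $h_n=r_x\Lambda^{-n}$. Let $K_n$ be the black cluster of $x$ in $\{v\in B_x:r_v\ge h_n\}$. Let $Y_n$ be the set of neighbours $y\in B_x$ of $K_n$ with $r_y<h_n$. By the ring lemma, these satisfy $r_y\ge h_{n+1}$.

Only finitely many discs have radius at least $h_n$, so $\mathbb P_{1/2}(Y_n\ne\emptyset)\ge c_1$. If $Y_n$ is entirely white, all later sets $Y_{n'}$ are empty. The colours in $Y_n$ are independent fair bits given $Y_n$, so for every $k$,
$$\sum_n\mathbb P_{1/2}(1\le|Y_n|\le k)\le2^k.$$
Hence some $n=n(x)\le2^{k+1}/c_1+1$ satisfies $\mathbb E_{1/2}|Y_n|\ge c_1k/2$.

Consider the vertices $y\in B_x$ with $h_{n+1}\le r_y<h_n$. They satisfy $B_y^+\subset B_x^+$. By comparing areas, each $B_y^+$ meets boundedly many of the others and contains boundedly many vertices of radius at least $h_n$. These bounds do not depend on $k$. So there is a deterministic set $Y$ of such vertices, with the sets $B_y^+$ disjoint, for which $\mathbb E_{1/2}|Y\cap Y_n|\ge c_2k$.

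Call $y\in Y$ *good* if $y\in Y_n$ and all vertices of $B_y^+$ of radius at least $h_n$ are black. Let $Z_x$ be the number of good vertices. Harris gives $\mathbb E_{1/2}Z_x\ge c_3k$. Fix $k$ with $c_3k\ge3$.

There is now an $M$, independent of $x$, such that $Z_x\le M$ and $Z_x$ depends on at most $M$ colours. Choose $p<1/2$ with $(2p)^M\ge2/3$. Then $\mathbb E_pZ_x\ge2$ for every $x$.

*Step 3: survival.* Fix $h>0$. Let $u(x)$ be the $\mathbb P_p$-probability that a black path in $B_x^+$ joins $x$ to a vertex of radius less than $h$. We claim that $u(x)\ge\delta:=\min(p,1/M)$ for all $x$.

This is clear if $r_x<h$. Treat the finitely many other vertices by induction on their radius. Condition on the colours of all vertices of radius at least $h_{n(x)}$. For good $y$, the events defining $u(y)$ are then independent, and each has conditional probability at least $u(y)\ge\delta$. Since $\delta Z_x\le1$,
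$$u(x)\ge\mathbb E_p\big[1-(1-\delta)^{Z_x}\big]\ge\tfrac\delta2\,\mathbb E_pZ_x\ge\delta.$$

Letting $h\to0$ shows that $x$ lies in an infinite black cluster with probability at least $\delta$. Hence $p_c\le p<1/2$. $\square$

## 8. Proof of Theorem C(b)

We construct long networks that white crosses reliably at a density below $1/2$, and whose volume is only slightly more than quadratic in their length.

*The networks.* Fix an even $m\ge4$. Put $\epsilon=1/(30(m+1)^2)$, and choose $K=O(\log m)$ with $(2/3)^K\le\epsilon$.

Take the portion of the triangular lattice on
$$\{0,\dots,m\}\times\{1,\dots,K(m+1)\},$$
with edge directions $(1,0),(0,1),(1,1)$. Its number $N$ of edges satisfies $m^2<N=O(m^2\log m)$. Add a terminal joined to the whole left column and a terminal joined to the whole right column. Call this graph $H_1$.

Let $H_0$ be a single edge. Obtain $H_{k+1}$ from $H_1$ by replacing every lattice edge with a copy of $H_k$, attached at its terminals. Edges incident to the two terminals are not replaced, so degrees are bounded uniformly in $k$.

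The distance between the terminals of $H_k$ is $\ell_k$, where $\ell_0=1$ and $\ell_{k+1}=m\ell_k+2$. Both boundary paths between the terminals have this length, and $m^k\le\ell_k\le2m^k$.

*White crossings.* The lattice portion contains $K$ disjoint Hex boards, each of size $(m+1)\times(m+1)$. At density $1/2$, each has a white left–right crossing with probability $1/2$. Fix a white density $q<1/2$ at which this probability is at least $0.4$.

Say that $H_k$ *works* if its terminals are joined by a path with white interior. We claim that it works with probability at least $1-\epsilon$. This is clear for $H_0$.

Assume it for $H_k$. In $H_{k+1}$, all the copies of $H_k$ on a given board work with probability at least $1-3(m+1)^2\epsilon=0.9$. So the $K$ boards are crossed independently, each with probability greater than $1/3$. Thus $H_{k+1}$ fails with probability at most $(2/3)^K\le\epsilon$.

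*The triangulation.* Fix a lattice edge $e_0$ of $H_1$ and a lattice cycle $\sigma$ surrounding it and disjoint from it. Identify $H_k$ with the copy on $e_0$ in $H_{k+1}$, and let $H$ be the increasing union.

Every nontriangular face of $H$ has even length at least 8. Fill it with a rectangular grid of the same perimeter, whose side lengths differ by at most 1. Add a diagonal to each unit square, using the diagonal through the corner in the four corner squares. No added edge joins two boundary vertices of a grid. The result is a bounded degree disc triangulation $G$.

For each $k$, consider the event that in $H_{k+1}$ the vertices of $\sigma$ are white and the copies of $H_k$ on its edges work. These events are independent, and each has probability at least $(q(1-\epsilon))^{|\sigma|}$. Almost surely infinitely many occur, so every finite set is surrounded by a white cycle. Hence
$$p_c(G)\ge1-q>1/2.$$

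*Isoperimetry.* Constants may now depend on $m$. Put $d=\log N/\log m>2$. The number $T_k$ of triangles in the filled $H_k$ satisfies $T_{k+1}\le NT_k+Cm^{2k}$. Hence $T_k\le CN^k$.

Define the area of a closed walk $w$ as the sum, over all triangles, of the absolute value of its winding number. We claim that
$$\operatorname{area}(w)\le C|w|^d.\tag{8}$$

First let $w$ be a simple cycle in $H$, and take a minimal copy of some $H_k$ containing it. Every cycle of $H_1$ uses a lattice edge. So $w$ traverses some copy of $H_{k-1}$ from terminal to terminal. Thus $|w|\ge m^{k-1}$, while $\operatorname{area}(w)\le CN^k$, which gives (8). Decomposing into simple cycles and backtracks extends (8) to all closed walks in $H$.

A closed walk within one grid has area at most $C|w|^2$. In any other closed walk in $G$, each excursion of length $n$ through a grid can be replaced by a boundary arc of that grid of length at most $Cn$. This changes the area by at most $Cn^2$. Since $d>2$, (8) follows in general.

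For finite connected $S$, the set $\partial S$ contains a cycle surrounding $S$, and this cycle encloses at least $|S|$ triangles. By (8), $|\partial S|\ge c|S|^{1/d}$. Summing over components and using bounded degree extends the inequality to all finite $S$.

Finally, $N=O(m^2\log m)$ gives $d\to2$ as $m\to\infty$. So $1/d>\alpha$ for large $m$. $\square$
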